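\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ca}{\mathrm{ca}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title{Form domination and the formation of corners, spirals and fractals in vortex sheets}
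\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singularities that an analytic vortex sheet can develop in finite time. We prove that every periodic quasiline of small dilatation is the final position of an analytic solution of the Birkhoff--Rott equation which is asymptotically flat in the past. Hence a sheet can form corners, roll up into logarithmic spirals, or turn into a curve of Hausdorff dimension larger than one. The proof rests on a form domination by operators of Hardy type, on Carleson boxes whose shape is set by the solution. The same domination shows that periodic weak solutions which are flat at every scale are analytic, with no assumption of rectifiability or of bounded vortex strength, and that the final vortex strength on a chord-arc curve is an $A_\infty$ weight.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shape of an analytic vortex sheet at the instant when it becomes singular. A vortex sheet is a solution of the two-dimensional Euler equations whose vorticity is carried by a curve. If the vorticity is positive and the curve is parametrized by half its circulation, the motion is governed by the Birkhoff--Rott equation
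\begin{equation}\label{eq:BR}
\partial_t\overline{z}(t,x)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_\R\frac{\dd y}{z(t,x)-z(t,y)}.
\end{equation}
The vortex strength, that is, the jump of the velocity across the curve, is $2/|\partial_xz|$. We consider periodic sheets, $z(t,x+1)=z(t,x)+1$.

Analytic data have analytic solutions for a short time \cite{SSBF81}, and the question of how these solutions break down goes back to Birkhoff \cite{Bi62}. The asymptotics of Moore \cite{Mo79} and the computations of Krasny \cite{Kr86} point to a blow-up of the curvature. Rigorous singular solutions come from prescribing half of the Cauchy data at the singular time. Duchon and Robert \cite{DR88} prescribe a graph whose slope is small in the Wiener algebra. Caflisch and Orellana \cite{CO89} obtain singularities of H\"older type in $\partial_xz$. Wu \cite{Wu06} prescribes one real component of $\log\partial_xz$ in $H^{3/2}$. In all these solutions the tangent is still continuous at the singular time. The regularity theory reaches further: Lebeau \cite{Le02} proved that $C^{1,\alpha}$ sheets of non-vanishing strength are analytic at interior times, and Wu \cite{Wu06} proved this for chord-arc sheets with strength bounded above and below and with $\log\partial_xz$ locally small in BMO.

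As far as we know, it has remained open whether an analytic sheet can lose its tangent, wind infinitely many times, or reach infinite length in finite time, and whether the problem of Duchon and Robert can be solved for Lipschitz graphs or chord-arc curves. The explicit spirals of Prandtl, for which see \cite{CKO24}, do not decide this, as they are singular at all times. We show that all three kinds of breakdown occur, and we solve that problem for a class of periodic curves which need not even be rectifiable.

Our method comes from the work of Auscher, Hou, Lorist and Ros\'en \cite{AHLR26} on operators on the half-space. They organize the interactions of an operator by Whitney regions and Carleson boxes, and they dominate its form by positive model operators of Hardy type. Only a local bound and some off-diagonal decay are required, and the decay may be weak and hold in an integrated sense. Estimates in function spaces are then read off from the model operators. This applies in particular to the causal and anti-causal Duhamel operators of elliptic problems, and \eqref{eq:BR} is an elliptic problem in the half-plane $t>0$, with one decaying and one growing mode.

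The theorems of \cite{AHLR26} cannot be quoted here, because the geometry is part of the unknown. If $\lambda(t,I)$ is the difference quotient of $z(t,\cdot)$ over an interval $I$, then the corresponding piece of the sheet evolves on the time scale $|\lambda(t,I)|^2|I|$. Near a rough curve, both the modulus and the argument of $\lambda$ may drift without bound as $I$ shrinks. So there is no fixed homogeneity and no fixed flat sheet to perturb from. We let the solution define its own Carleson boxes and carry out the domination on these. Let $a(t,I)$ measure how far $z(t,\cdot)$ is from an affine map on $I$, and let $\beta$ measure how far the arcs of the curve at $t=0$ are from straight lines. For a solution on $t\ge0$ with $\delta=\sup a$ small, the domination reads
\begin{equation}\label{eq:intro}
a\lesssim H\beta+\delta\,Ha,\qquad\text{and consequently}\qquad a\lesssim H\beta,
\end{equation}
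where $H$ is an operator of Hardy type. See Theorem~\ref{thm:dom}. No derivative of $z$ enters this estimate.

\medskip

We use \eqref{eq:intro} in three ways. The decay of $H$ away from the boundary shows that weak solutions with small $\delta$ are analytic at interior times, see Theorem~\ref{thm:reg}. The boundedness of $H$ in the supremum norm is an a priori estimate that also holds for rows of point vortices, uniformly in their number. Together with the Brouwer degree it gives our main result, Theorem~\ref{thm:main}: \emph{every periodic quasiline of small dilatation is the position at $t=0$ of a vortex sheet that is analytic for all $t>0$ and flattens as $t\to\infty$.} Reversing time, we obtain corners, spirals and fractals in Section~\ref{sec:sing}. Finally, the boundedness of $H$ in the tent space $T^{\infty,2}$ shows that on a chord-arc curve the vorticity has an $A_\infty$ density, see Section~\ref{sec:tent}.

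We do not prove that the curve determines the vorticity uniquely. Also, like the earlier singular solutions, ours are built from their final state, so they give no information on the singularities of generic data.

\medskip

The following notation is in force in the whole paper.
\begin{itemize}
\item $\X$ is either $\R$ with Lebesgue measure or $\Z$ with counting measure. Integrals in $x$ and $y$ are over $\X$, and $\ip{u}{\psi}=\int u\psi$. We write $\nabla\psi$ for $\psi'$ on $\R$ and for $\psi(\cdot+1)-\psi$ on $\Z$.
\item An interval is a set $I=[p,q]$ with $p<q$ in $\X$, and $|I|=q-p$.
\item We fix the exponents $\eta=\frac1{100}$, $\gamma=\frac34$ and $\theta=\frac78$.
\item The constants implicit in $\lesssim$ and $\eqsim$ are absolute unless we say otherwise.
\end{itemize}

\section{Flat solutions}\label{sec:flat}

In this section we introduce a class of solutions that contains both sheets ($\X=\R$) and rows of point vortices ($\X=\Z$).

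\subsection{Definition}

Let $N$ be a positive integer, $L\in\C\setminus\{0\}$ and $0<T<\infty$. Consider a continuous map $z\colon[0,T]\times\X\to\C$ such that $z(t,\cdot)$ is injective and $z(t,x+N)=z(t,x)+L$. A \emph{cell} is a pair $Q=(t,I)$, where $t\in[0,T]$ and $I=[p,q]$ is an interval. Cells play the role of Whitney regions, with height $|Q|:=|I|$. Set
\[
\lambda(Q):=\frac{z(t,q)-z(t,p)}{q-p},\qquad
e_Q(x):=\frac{z(t,x)-z(t,p)}{z(t,q)-z(t,p)}-\frac{x-p}{q-p},
\]
and
\[
a(Q):=\sup_{I\cap\X}|e_Q|,\qquad \beta(Q):=\sup_{I\cap\X}|\im e_Q|,\qquad \Theta(Q):=|\lambda(Q)|^2|Q|.
\]
Note that $\beta\le a$, and that $\beta(Q)$ only measures the distance of an arc from the line through its endpoints. It does not see the parametrization.

In the next definition $\delta_0\in(0,\frac18]$ is an absolute constant. We shall decrease it finitely many times in Sections~\ref{sec:flat} and~\ref{sec:dom}.

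\begin{definition}[Flat solutions]\label{def:flat}
We call $z$ a \emph{flat solution} if $\delta:=\sup_Qa(Q)\le\delta_0$ and if, for all $N$-periodic Lipschitz functions $\varphi$,
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\int_{[0,N)}\varphi\,\overline z\dd x
=\frac1{2iL}\iint_{[0,N)^2,\ x\ne y}(\varphi(x)-\varphi(y))\cot\frac{\pi(z(t,x)-z(t,y))}L\dd x\dd y.
\end{equation}
\end{definition}

One obtains \eqref{eq:weak} from \eqref{eq:BR} by summing over periods and using the antisymmetry of the kernel, as in the weak formulation of Delort and Schochet \cite{De91,Sc95}. For $\X=\Z$ it is the system of ordinary differential equations for a periodic row of point vortices. This approximation of a sheet is due to Rosenhead \cite{Ro31}; for its convergence in the analytic case see \cite{CL89}.

\subsection{Elementary properties}

The class of flat solutions is invariant under
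\begin{equation}\label{eq:sym}
z\mapsto c^{-1}z(|c|^2t,x+x_0)\quad(c\in\C\setminus\{0\},\ x_0\in\X),\qquad z\mapsto\overline z(T-t,x).
\end{equation}
The numbers $a$ and $\beta$ are preserved, and $\Theta$ scales like time. The next lemma does not use the equation.

\begin{lemma}[Chains]\label{lem:chain}
Assume $\delta\le\delta_0$. Given $I\subseteq J$, choose intervals $I=I_0\subsetneq\dots\subsetneq I_m=J$ with $|I_k|=\min\{2^k|I|,|J|\}$. Then $\lambda(t,I)/\lambda(t,J)=e^w$ with $|w|\le8\sum_{k=1}^ma(t,I_k)$. In particular,
\begin{equation}\label{eq:power}
\frac12\Bigl(\frac{|I|}{|J|}\Bigr)^\eta\le\Bigl|\frac{\lambda(t,I)}{\lambda(t,J)}\Bigr|^2\le2\Bigl(\frac{|J|}{|I|}\Bigr)^\eta.
\end{equation}
If $L=N$ and $|Q|\ge N$, then
\begin{equation}\label{eq:long}
|\lambda(Q)-1|\le2\delta N/|Q|,\qquad a(Q)\le4\delta N/|Q|.
\end{equation}
\end{lemma}

\begin{proof}
Evaluating $e_{(t,I_k)}$ at the endpoints of $I_{k-1}$ gives $|\lambda(t,I_{k-1})/\lambda(t,I_k)-1|\le4a(t,I_k)\le\frac12$. We take logarithms and sum. Since $m\le1+\log_2(|J|/|I|)$, we get \eqref{eq:power} for small $\delta_0$. For \eqref{eq:long}, note that $z(t,x)-z(t,0)-x$ is periodic and bounded by $\delta N$.
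\end{proof}

As $\lambda=L/N$ on intervals of length $N$, the lemma shows that the integrand in \eqref{eq:weak} is $O(\dist(x-y,N\Z)^{-\eta})$. So the integral converges and is continuous in $t$.

We next separate the linear part of the equation. At a given time, write $\lambda_{xy}=(z(x)-z(y))/(x-y)$. For $g$ holomorphic on $\C\setminus\{0\}$, put
\[
\ip{F_g(t)}{\psi}:=\lim_{\varepsilon\to0}\int\psi(x)\Bigl(\lim_{R\to\infty}\int_{\varepsilon<|x-y|<R}\frac{g(\lambda_{xy})}{x-y}\dd y\Bigr)\dd x.
\]
The inner limit exists uniformly in $x$, because $\lambda_{xy}=L/N+O(|x-y|^{-1})$. Applied to the periodization of $\psi$, \eqref{eq:weak} says that $\pi i\,\partial_t\overline z=F_{1/\lambda}$. Let $v:=z-Lx/N$ be the periodic part of $z$. Then $F_1=0$ and $F_\lambda=\pi\Lambda v$, where
\[
\Lambda v(x):=\frac1\pi\,\mathrm{p.v.}\!\int_{y\ne x}\frac{v(x)-v(y)}{(x-y)^2}\dd y.
\]
With $g_1(\lambda):=\lambda^{-1}-1$ and $g_2(\lambda):=(\lambda-1)(1-\lambda^{-1})$, we obtain, in the sense of periodic distributions,
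\begin{equation}\label{eq:split}
\partial_t\overline v=\frac1{\pi i}F_{g_1}=i\Lambda v+\frac1{\pi i}F_{g_2}.
\end{equation}
Hence $v^\pm:=\re v\pm\im v$ satisfy
\begin{equation}\label{eq:pm}
\partial_tv^\pm=\mp\Lambda v^\pm+G^\pm,\qquad |\ip{G^\pm}{\psi}|\le|\ip{F_{g_2}}{\psi}|\quad\text{for real }\psi.
\end{equation}
Following \cite{DR88}, we shall integrate $v^+$ forward and $v^-$ backward in time.

\section{Form domination of the Birkhoff--Rott integral}\label{sec:dom}

In this section $z$ is a flat solution, and our goal is to dominate $a$ by a model operator applied to boundary values. The \emph{Carleson box} of a cell $P=(t,J)$ is the set of cells
\[
P^\ca:=\{(s,I):I\subseteq J,\ |s-t|\le\Theta(P)\}.
\]
For a non-negative function $b$ on cells, we define
\[
Hb(Q):=\sup\Bigl\{\Bigl(\frac{|Q|\,|Q'|}{|P|^2}\Bigr)^\gamma b(Q'):\ P,Q'\text{ cells with }Q,Q'\in P^\ca\Bigr\}.
\]
This is a Hardy operator over Carleson boxes, in supremum form, followed by its dual. It is monotone and subadditive, it is invariant under \eqref{eq:sym}, and $b\le Hb\le\sup b$.

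\subsection{The estimate at a fixed time}

Let $I,I'\subseteq J$ and $Y=|J|^2/(|I||I'|)$. On the chains $(I_k)$ and $(I'_k)$ joining $I$ and $I'$ to $J$, the definition of $H$ gives
\begin{equation}\label{eq:twochains}
a(t,I_k)\le\Bigl(\frac{|I_k|}{|I|}\Bigr)^\gamma Ha(t,I),\qquad
a(t,I'_k)\le\Bigl(\frac{|J|^2}{|I||I'_k|}\Bigr)^\gamma Ha(t,I).
\end{equation}
Summing, we infer from Lemma~\ref{lem:chain} that
\begin{equation}\label{eq:sametime}
\lambda(t,I')/\lambda(t,I)=e^w,\qquad |w|\lesssim\min\{\delta(1+\log Y),\,Y^\gamma Ha(t,I)\}.
\end{equation}
Bounds of this kind control the forms $\ip{F_{g_j}}{\psi}$. For $\rho>0$ we use the norm
\[
\|\psi\|_\rho:=\int|\psi(x)|\Bigl(1+\frac{|x|}\rho\Bigr)^{1+\theta}\dd x.
\]

\begin{prop}\label{prop:form}
Let $r\in\X$, $0<r\le\rho$, $0<\tau\le\rho$ and $A,M\ge0$, and set
\begin{equation}\label{eq:X}
X=X(x,y):=\frac{(\rho+|x|+|y|)^2}{r|x-y|}\ge1.
\end{equation}
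Suppose that at time $s$ we have, for all $x\ne y$,
\begin{equation}\label{eq:hyp}
\lambda_{xy}=e^w,\qquad|w|\le C_1\min\{\delta(1+\log X),\,AX^{4/5}\},
\end{equation}
where $C_1\delta\le\eta$. If $\int\psi=0$, $\|\psi\|_\rho\le M$ and $\|\nabla\psi\|_\rho\le M/\tau$, then
\[
|\ip{F_{g_j}(s)}{\psi}|\lesssim\delta^{j-1}AM\Bigl(\frac{\rho^2}{r\tau}\Bigr)^\theta,\qquad j=1,2,
\]
with an implicit constant depending only on $C_1$.
\end{prop}

\begin{proof}
Write $g=g_j$ and $B=\delta^{j-1}A$. From $|e^{\pm w}-1|\le|w|e^{|w|}$ we get
\begin{equation}\label{eq:lam}
|\lambda_{xy}^{\pm1}|\lesssim X^\eta,\qquad|\lambda_{xy}^{\pm1}-1|\lesssim\min\{\delta X^{2\eta},AX^{0.81}\},\qquad|g(\lambda_{xy})|\lesssim BX^{0.83}.
\end{equation}

Consider first the part $|x-y|\le\rho$. By antisymmetry it equals
\[
\int_{0<n\le\rho}\int g(\lambda_{x,x+n})\bigl(\psi(x+n)-\psi(x)\bigr)\dd x\,\frac{\mathrm dn}n.
\]
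Here $X(x,x+n)\lesssim\frac{\rho^2}{rn}(1+\frac{|x|}\rho)^2$ and $\|\psi(\cdot+n)-\psi\|_\rho\lesssim M\min\{1,n/\tau\}$. As $2\theta\le1+\theta$, the integral converges absolutely and is at most a constant times
\[
BM\int_{n>0}\Bigl(\frac{\rho^2}{rn}\Bigr)^\theta\min\Bigl\{1,\frac n\tau\Bigr\}\frac{\mathrm dn}n\lesssim BM\Bigl(\frac{\rho^2}{r\tau}\Bigr)^\theta.
\]

The remaining part is $\ip{\Phi-\Phi(0)}{\psi}$, where $\Phi(x)=\int_{|x-y|>\rho}K(x,y)\dd y$ and $K(x,y)=g(\lambda_{xy})/(x-y)$. The centre of the truncation at infinity does not matter, since $K(x,y)\to0$ as $|y|\to\infty$. As $\tau\le\rho$, it suffices to show that
\begin{equation}\label{eq:far}
|\Phi(x)-\Phi(0)|\lesssim B\Bigl(\frac{R^2}{r\rho}\Bigr)^\theta,\qquad R:=\rho+|x|,\quad x\ne0.
\end{equation}
The region $|y|\le2R$ contributes to each of $\Phi(x)$ and $\Phi(0)$ at most a constant times $B\int_{n>\rho}(\frac{R^2}{rn})^\theta\frac{\mathrm dn}n$, which has the required size. For $|y|>2R$ we use the identities
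\[
\lambda_{xy}-\lambda_{0y}=\frac{x(\lambda_{0y}-\lambda_{0x})}{y-x},\qquad
\frac{g_1(\lambda)-g_1(\lambda')}{\lambda-\lambda'}=-\frac1{\lambda\lambda'},\qquad
\frac{g_2(\lambda)-g_2(\lambda')}{\lambda-\lambda'}=1-\frac1{\lambda\lambda'}.
\]
We have $X(x,y)\eqsim X(0,y)\eqsim|y|/r$ and $X(0,x)=R^2/(r|x|)$. By \eqref{eq:lam}, the divided difference of $g_j$ at $\lambda_{xy},\lambda_{0y}$ is $O(\delta^{j-1}(|y|/r)^{3\eta})$, and so
\[
|K(x,y)-K(0,y)|\lesssim B\,\frac{|x|}{y^2}\Bigl(\frac{|y|}r\Bigr)^{0.03}\Bigl[\Bigl(\frac{|y|}r\Bigr)^{0.81}+\Bigl(\frac{R^2}{r|x|}\Bigr)^{0.81}\Bigr].
\]
The integral over $|y|>2R$ is $O(B(R/r)^{0.84})$, because $|x|\le R$. This proves \eqref{eq:far}.
\end{proof}

\subsection{The model operator}

We first use the equation to see that $\Theta$ is the correct time scale.

\begin{lemma}\label{lem:time}
Let $P=(t,J)$ and $E=\{s\in[0,T]:|s-t|\le\Theta(P)\}$. For $s,s'\in E$ we have $\frac12\Theta(P)\le\Theta(s,J)\le2\Theta(P)$ and
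\[
\lambda(s',J)/\lambda(s,J)=e^w,\qquad|w|\lesssim\sup_{\sigma\in E}Ha(\sigma,J)\le\delta.
\]
\end{lemma}

\begin{proof}
We may assume $J=[0,r]$. Take a real Lipschitz function $\varphi$ supported in $J$, odd about the midpoint, with $\int x\varphi=1$, $\int|\varphi|\lesssim r^{-1}$ and $\int|\nabla\varphi|\lesssim r^{-2}$. Set $\widetilde\lambda(s):=\ip{z(s)}{\varphi}$. We claim that for all $s\in[0,T]$,
\begin{equation}\label{eq:smoothslope}
\Bigl|\frac{\widetilde\lambda(s)}{\lambda(s,J)}-1\Bigr|\lesssim a(s,J),\qquad
\Bigl|\frac{\widetilde\lambda'(s)}{\lambda(s,J)}\Bigr|\lesssim\frac{Ha(s,J)}{\Theta(s,J)}.
\end{equation}
The first quantity equals $r|\ip{e_{(s,J)}}{\varphi}|$, which gives the first bound. For the second, \eqref{eq:sym} allows us to assume $\lambda(s,J)=1$. By \eqref{eq:sametime}, the hypothesis \eqref{eq:hyp} then holds with $\rho=r$ and $A=Ha(s,J)$. The bound follows from \eqref{eq:split} and Proposition~\ref{prop:form} with $j=1$, $\tau=r$ and $M\eqsim1/r$.

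By \eqref{eq:smoothslope}, the derivative of $|\widetilde\lambda|^2$ is $O(\delta/r)$. Hence $|\widetilde\lambda|^2$ varies by $O(\delta|\lambda(P)|^2)$ on $E$, which proves the bounds for $\Theta(s,J)$ if $\delta_0$ is small. Integrating $\widetilde\lambda'/\widetilde\lambda$ from $s$ to $s'$ gives the bound for $w$.
\end{proof}

\begin{prop}\label{prop:model}\leavevmode
\begin{enumerate}[label=\normalfont(\roman*)]
\item\label{it:HH} For every $b\ge0$ we have $H(Hb)\lesssim Hb$.
\item\label{it:slope} If $Q,Q'\in P^\ca$ and $Y=|P|^2/(|Q||Q'|)$, then $\lambda(Q')/\lambda(Q)=e^w$ with
\[
|w|\lesssim\min\{\delta(1+\log Y),\,Y^\gamma Ha(Q)\}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For \ref{it:HH}, let $Q,Q'\in P_1^\ca$ and $Q',Q''\in P_2^\ca$, where $P_i=(t_i,J_i)$, and let $s$ be the time of $Q'$. The intervals $J_1$ and $J_2$ intersect. Choose $J\supseteq J_1\cup J_2$ with $|J|=C\max_i|J_i|$, where $C$ is a large absolute integer. By \eqref{eq:power} and Lemma~\ref{lem:time}, $\Theta(s,J)\ge4\Theta(s,J_i)\ge2\Theta(P_i)$. Therefore $(s,J)^\ca$ contains $Q$ and $Q''$. Since $|Q'|\le\min_i|P_i|$,
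\[
\frac{|Q||Q'|}{|P_1|^2}\cdot\frac{|Q'||Q''|}{|P_2|^2}\le C^2\,\frac{|Q||Q''|}{|J|^2},
\]
which proves \ref{it:HH}.

For \ref{it:slope}, let $Q=(s,I)$, $Q'=(s',I')$ and $P=(t,J)$. We pass from $Q$ to $(s,J)$, then to $(s',J)$, then to $Q'$. The first and last steps are estimated as in \eqref{eq:twochains} and \eqref{eq:sametime}, since the cells $(s',I'_k)$ lie in $P^\ca$. For the middle step we use Lemma~\ref{lem:time}. For $\sigma\in E$ the cell $(\sigma,J)$ lies in $P^\ca$, so that
\[
Ha(\sigma,J)\le(|P|/|Q|)^\gamma H(Ha)(Q)\lesssim Y^\gamma Ha(Q).\qedhere
\]
\end{proof}

\subsection{Off-diagonal estimates}

Let $p_\tau$ be the convolution kernel of $e^{-\tau\Lambda}$ on $\X$. It is even, and it is a probability density because $-\Lambda$ generates a jump process.

\begin{lemma}\label{lem:kernel}
Let $x_0,r\in\X$ with $0\le x_0\le r$ and $r>0$. For $\tau>0$ set $\rho=r+\tau$ and
\[
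\psi_\tau(x):=p_\tau(x-x_0)-\Bigl(1-\frac{x_0}r\Bigr)p_\tau(x)-\frac{x_0}r\,p_\tau(x-r).
\]
Then $\psi_\tau$ annihilates affine functions, and $\|\psi_\tau\|_\rho+\tau\|\nabla\psi_\tau\|_\rho\lesssim(r/\rho)^2$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:poisson}
|\nabla^kp_\tau(x)|\lesssim(\tau+|x|)^{-1-k},\qquad0\le k\le3.
\end{equation}
On $\R$, $p_\tau$ is the Poisson kernel and this is classical. On $\Z$, the symbol of $\Lambda$ is $m(\xi)=\xi(2\pi-\xi)/(2\pi)$ for $0\le\xi\le2\pi$, and
\[
\nabla^kp_\tau(x)=\frac1{2\pi}\int_0^{2\pi}\chi(\xi)e^{ix\xi}\dd\xi,\qquad\chi(\xi):=(e^{i\xi}-1)^ke^{-\tau m(\xi)}.
\]
With $d=\min\{\xi,2\pi-\xi\}$ we have $|\chi|\le d^ke^{-\tau d/2}$, which gives the bound $\tau^{-1-k}$. Moreover, $\chi$ vanishes to order $k$ at both endpoints, $|\chi^{(k)}|=k!$ there, and
\[
\int_0^{2\pi}|\chi^{(k+1)}|\dd\xi\lesssim1+\sum_{l=0}^k(1+\tau)^{l+1}\int_0^{2\pi}d^{\,l}e^{-\tau d/2}\dd\xi\lesssim1.
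\]
Integrating by parts $k+1$ times gives the bound $|x|^{-1-k}$, and \eqref{eq:poisson} follows.

The function $\psi_\tau$ is the convolution of $\nabla^2p_\tau$ with a function supported in $[0,r]$ and bounded by $r$. By \eqref{eq:poisson}, it annihilates affine functions and satisfies
\[
|\nabla^k\psi_\tau(x)|\lesssim r^2(\rho+|x|)^{-3-k}\qquad\text{if }\tau+|x|\ge4r,\quad k=0,1.
\]
As $\theta<1$, this region contributes as claimed. The other region is empty unless $\rho\eqsim r$, and there we use $\int|\psi_\tau|\le2$ and $\int|\nabla\psi_\tau|\le2\int|\nabla p_\tau|\lesssim1/\tau$. (On $\Z$, the last bound is trivial for $\tau\le1$.)
\end{proof}

\subsection{The domination theorem}

We can now prove the central estimate. At $t=0$ it involves only $\beta$, that is, only the shape of the curve.

\begin{theorem}\label{thm:dom}
Let $z$ be a flat solution on $[0,T]\times\X$. Define $b(0,I)=\beta(0,I)$, $b(T,I)=a(T,I)$, and $b(t,I)=0$ for $0<t<T$. Then $a\lesssim Hb$.
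\end{theorem}

\begin{proof}
It suffices to prove
\begin{equation}\label{eq:goal}
a\lesssim Hb+\delta Ha.
\end{equation}
Indeed, applying $H$ and Proposition~\ref{prop:model}\ref{it:HH} gives $Ha\lesssim Hb+\delta Ha$. Since $Ha$ is finite, the last term is absorbed when $\delta_0$ is small.

Fix a cell $Q_0$. By \eqref{eq:sym} we may assume $Q_0=(t_0,[0,r])$ and $\lambda(Q_0)=1$, so that $\Theta(Q_0)=r$. Put $A=Ha(Q_0)$ and $B=Hb(Q_0)+\delta A$. Fix $x_0\in[0,r]\cap\X$ and let $\psi_\tau$ be as in Lemma~\ref{lem:kernel}. In Steps 1 to 3, we let $s\in[0,T]$, $\tau>|s-t_0|$ and $\rho=r+\tau$, and $X$ is given by \eqref{eq:X}.

\emph{Step 1: A common Carleson box.} Let $x<y$ and $R=\rho+|x|+|y|$. By \eqref{eq:power}, there is an interval $J\supseteq[0,r]\cup[x,y]$ with $|J|\eqsim r(R/r)^{1/(1-\eta)}$ and $\Theta(t_0,J)\ge R$. Then $(t_0,J)^\ca$ contains $Q_0$ and $Q=(s,[x,y])$. As $X\ge R/r$, we have $|J|^2/(|Q_0||Q|)\lesssim X^{1+3\eta}$. Since $\gamma(1+3\eta)\le\frac45$, we obtain
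\begin{equation}\label{eq:growth}
a(Q)\lesssim X^{4/5}A,\qquad b(Q)\lesssim X^{4/5}Hb(Q_0).
\end{equation}
Moreover, Proposition~\ref{prop:model}\ref{it:slope} gives \eqref{eq:hyp} with an absolute constant $C_1$, and hence also \eqref{eq:lam}.

\emph{Step 2: The nonlinear term.} By Proposition~\ref{prop:form} with $j=2$ and Lemma~\ref{lem:kernel},
\begin{equation}\label{eq:force}
|\ip{G^\pm(s)}{\psi_\tau}|\lesssim\delta A\min\bigl\{(r/\tau)^\theta,(r/\tau)^{2-\theta}\bigr\}.
\end{equation}
The integral of the right-hand side over $\tau\in(0,\infty)$ is $O(\delta Ar)$.

\emph{Step 3: The boundary terms.} We claim that
\begin{equation}\label{eq:bdry}
|\ip{U}{\psi_\tau}|\lesssim Br\qquad\text{if }s=0,\ U=\im z(0,\cdot),\quad\text{or if }s=T,\ U=z(T,\cdot).
\end{equation}
Take $R_0\in\X\cap[\rho,2\rho]$, let $J_k=[-2^kR_0,2^kR_0]$ and $Q_k=(s,J_k)$ for $k\ge0$, and let $U_k$ be the affine function that agrees with $U$ at the endpoints of $J_k$. On $J_k$, the difference between $z(s,\cdot)$ and its affine interpolant is $|J_k|\lambda(Q_k)e_{Q_k}$. Thus in both cases
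\[
\frac1{|J_k|}\sup_{J_k\cap\X}|U-U_k|\le|\lambda(Q_k)|\,b(Q_k)+|\lambda(Q_k)-1|\,a(Q_k)\lesssim B\Bigl(\frac{2^k\rho}r\Bigr)^\theta,
\]
by \eqref{eq:lam} and \eqref{eq:growth}. This also bounds $U_k-U_{k-1}$ at the endpoints of $J_{k-1}$. Telescoping, we find
\[
|U(x)-U_0(x)|\lesssim B\rho\Bigl(\frac\rho r\Bigr)^\theta\Bigl(1+\frac{|x|}\rho\Bigr)^{1+\theta}.
\]
By Lemma~\ref{lem:kernel}, $|\ip{U}{\psi_\tau}|=|\ip{U-U_0}{\psi_\tau}|\lesssim Br(r/\rho)^{1-\theta}$, which proves \eqref{eq:bdry}. As $z-v$ is linear in $x$, we may replace $z$ by $v$ in \eqref{eq:bdry}.

\emph{Step 4: Causal and anti-causal integration.} Let $\sigma>0$. We have $\partial_\tau\psi_\tau=-\Lambda\psi_\tau$, and on $\R$ the periodization of $\psi_\tau$ is smooth for $\tau>0$. Testing \eqref{eq:pm} and using $v^+(0)=2\im v(0)+v^-(0)$, we get
\begin{align*}
\ip{v^-(t_0)}{\psi_\sigma}&=\ip{v^-(T)}{\psi_{T-t_0+\sigma}}-\int_{t_0}^T\ip{G^-(s)}{\psi_{s-t_0+\sigma}}\dd s,\\
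\ip{v^+(t_0)}{\psi_\sigma}&=2\ip{\im v(0)}{\psi_{t_0+\sigma}}+\int_0^{t_0}\ip{G^+(s)}{\psi_{t_0-s+\sigma}}\dd s\\
&\qquad+\ip{v^-(T)}{\psi_{T+t_0+\sigma}}-\int_0^T\ip{G^-(s)}{\psi_{s+t_0+\sigma}}\dd s.
\end{align*}
In every term on the right, a quantity at time $s$ is paired with some $\psi_\tau$ with $\tau>|s-t_0|$. So \eqref{eq:force} and \eqref{eq:bdry} give $|\ip{v(t_0)}{\psi_\sigma}|\lesssim Br$. As $\sigma\to0$, the pairing tends to $r\,e_{Q_0}(x_0)$. Taking the supremum over $x_0$ proves \eqref{eq:goal}.
\end{proof}

From now on $\delta_0$ is fixed.

\section{Regularity and existence of flat solutions}\label{sec:exist}

In this section we combine Theorem~\ref{thm:dom} with two simple properties of $H$: it is bounded in the supremum norm, and it decays in time.

\subsection{A priori estimates and regularity}

Put $\ell(t):=\min\{t^2,t^{1/2}\}$, and let $a_s$ be the function that equals $a$ on the cells at time $s$ and vanishes on all other cells.

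\begin{lemma}\label{lem:decay}
If $z$ is a flat solution with $L=N$, then for $t\ne s$
\[
Ha_s(t,I)\lesssim\delta\Bigl(\frac{\min\{|I|/N,1\}}{\ell(|t-s|/N)}\Bigr)^\gamma.
\]
\end{lemma}

\begin{proof}
Suppose that $P^\ca$ contains $(t,I)$ and a cell $Q'$ at time $s$. Then $\Theta(P)\ge|t-s|/2$. Comparing $P$ with a cell of length $N$ by \eqref{eq:power}, we get $\Theta(P)/N\le2\max\{(|P|/N)^{1/2},(|P|/N)^2\}$. Hence $|P|\gtrsim N\ell(|t-s|/N)$. Now $(|I||Q'|/|P|^2)^\gamma a(Q')$ is at most $\delta(|I|/|P|)^\gamma$, and by \eqref{eq:long} it is also at most $4\delta(N/|P|)^\gamma$.
\end{proof}

We shall use the following case of Wu's regularity theorem \cite{Wu06}, see also \cite{Le02}. \emph{If $z\in C^1([t_1,t_2]\times\R)$ solves \eqref{eq:BR} and $z(t,\cdot)$ is bi-Lipschitz uniformly in $t$, then $z(t,\cdot)$ is real analytic for $t_1<t<t_2$.} Her additional hypothesis, that $\log\partial_xz$ has small mean oscillation on short intervals locally, is automatic here by continuity.

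\begin{theorem}[Regularity]\label{thm:reg}
Let $z$ be a flat solution on $[0,T]\times\R$ with $N=L=1$. Then $z$ is a $C^1$ solution of \eqref{eq:BR} on $(0,T)\times\R$. For $0<t<T$, the map $z(t,\cdot)$ is real analytic and bi-Lipschitz, and $\partial_xz(t,x)=e^w$ with
\begin{equation}\label{eq:flatten}
|w|\lesssim\delta\,\ell(\min\{t,T-t\})^{-\gamma}.
\end{equation}
\end{theorem}

\begin{proof}
Write $\ell=\ell(\min\{t,T-t\})$. Since $b\le a_0+a_T$, Theorem~\ref{thm:dom} and Lemma~\ref{lem:decay} give $a(t,I)\lesssim\delta(|I|/\ell)^\gamma$. By Lemma~\ref{lem:chain},
\[
\lambda(t,I)/\lambda(t,J)=e^w,\qquad|w|\lesssim\delta(|J|/\ell)^\gamma\qquad\text{for }I\subseteq J.
\]
Taking $|J|=1$ and recalling \eqref{eq:long}, we see that $z(t,\cdot)$ is bi-Lipschitz. Letting $J$ shrink, we see that the difference quotients converge uniformly, that $z(t,\cdot)\in C^{1,\gamma}$, and that \eqref{eq:flatten} holds. All of this is uniform for $t$ in compact subsets of $(0,T)$. Consequently $\partial_xz$ is continuous, and the principal value in \eqref{eq:BR} converges locally uniformly to a continuous function. By \eqref{eq:weak}, $z$ is a $C^1$ solution of \eqref{eq:BR}. Analyticity follows from Wu's theorem.
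\end{proof}

\subsection{Rows of point vortices on a quasiline}

\begin{definition}[Periodic quasilines]
Let $0\le k<1$. A \emph{periodic $k$-quasiline} is a curve $\Gamma=f(\R)$, where $f$ is a quasiconformal homeomorphism of $\C$ with $f(w+1)=f(w)+1$ whose Beltrami coefficient $\mu=\overline\partial f/\partial f$ satisfies $\|\mu\|_\infty\le k$.
\end{definition}

After a translation we may assume $f(0)=0$. We recall the following from \cite{AB60}, see also \cite{AIM09}. For $\|\mu\|_\infty<1$ there is a unique quasiconformal map $f^\mu$ of $\C$ with coefficient $\mu$ that fixes $0$ and $1$. The value $f^{\zeta\mu}(w)$ is continuous in $(\zeta,w)$ and holomorphic in $\zeta$. The maps $f^\mu$ with $\|\mu\|_\infty\le\frac12$ are uniformly bounded on compact sets.

By the Schwarz lemma it follows that $|f^\mu(y)-y|\lesssim\|\mu\|_\infty$ for $y\in[0,1]$ and $\|\mu\|_\infty\le\frac12$. Let $k\le\frac12$ and $f_s:=f^{s\mu}$ for $0\le s\le1$, so that $f_0$ is the identity and $f_1=f$. Composing with similarities, we obtain
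\begin{equation}\label{eq:qc}
\Bigl|\im\frac{f_s(y)-f_s(p)}{f_s(q)-f_s(p)}\Bigr|\lesssim sk\qquad\text{for real }p<y<q.
\end{equation}
Also $f_s(w+1)=f_s(w)+1$. Indeed, as $\mu$ is periodic, $f_s(f_s^{-1}(\cdot)+1)$ is a conformal automorphism of $\C$, which has no fixed point and sends $0$ to $1$.

\begin{prop}\label{prop:points}
There are absolute constants $k_0>0$, $C_0$ and $N_0$, with $C_0k_0\le\delta_0/2$, such that the following holds. If $\Gamma=f(\R)$ is a periodic $k$-quasiline with $k\le k_0$ and $f(0)=0$, and if $N\ge N_0$, then there is a flat solution on $[0,N^2]\times\Z$ with $L=N$, $\delta\le C_0k$, $z(0,0)=0$ and $z(0,\Z)\subseteq N\Gamma$.
\end{prop}

\begin{proof}
Let $T=N^2$. The strictly increasing sequences $h\colon\Z\to\R$ with $h_0=0$ and $h_{j+N}=h_j+1$ form an open simplex $\Sigma$ in $\R^{N-1}$. For $(s,h)\in[0,1]\times\Sigma$, solve the point vortex system \eqref{eq:weak} with $z(0,j)=Nf_s(h_j)$. Let $\mathcal O$ be the set of $(s,h)$ for which the solution exists on $[0,T]$ and has $\delta<\delta_0$. This set is relatively open. Indeed, $a(t,I)=O(1/|I|)$ locally uniformly in $(s,h)$, and up to periodicity there are finitely many intervals of bounded length. Define the continuous map
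\[
\Psi\colon\mathcal O\to\R^{N-1},\qquad\Psi(s,h):=\bigl(\im(z(T,j)-z(T,0))\bigr)_{j=1}^{N-1}.
\]

Suppose that $\Psi(s,h)=0$. Then $\beta(T,\cdot)=0$, while $\beta(0,\cdot)\lesssim sk$ by \eqref{eq:qc}. For $t\le T/2$, Theorem~\ref{thm:dom} and Lemma~\ref{lem:decay} give
\[
a(t,I)\lesssim sk+\delta N^{-\gamma/2}.
\]
For $t\ge T/2$ the same bound follows by applying them to $\overline z(T-t,x)$. Taking the supremum and choosing $N_0$ large, we obtain
\begin{equation}\label{eq:apriori}
\delta\le C_0sk.
\end{equation}
Choose $k_0\le\frac12$ with $C_0k_0\le\delta_0/2$.

The zero set of $\Psi$ is compact. To see this, note that by \eqref{eq:power} and \eqref{eq:long} the distances between the vortices are bounded below in terms of $N$, so their velocities are bounded. Any sequence of zeros therefore has a subsequence for which the solutions converge uniformly to a solution without collisions and with $\delta\le\delta_0/2$. The limit of the parameters lies in $\mathcal O$. By the homotopy invariance of the Brouwer degree, the degree of $\Psi(s,\cdot)$ at $0$ on the slice $\{h:(s,h)\in\mathcal O\}$ does not depend on $s$.

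For $s=0$, \eqref{eq:apriori} forces $\delta=0$. So the only zero is $h_j=j/N$, which corresponds to the stationary row $z(t,j)=j$. The linearized system there is $\partial_t\overline v=i\Lambda v$. For real $v(0)$ it gives $\im v(T)=-\sinh(T\Lambda)v(0)$. This map is invertible on periodic sequences modulo constants, since $m(2\pi j/N)>0$ for $0<j<N$. Hence the degree is $\pm1$, and $\Psi(1,\cdot)$ has a zero.
\end{proof}

\subsection{Existence of vortex sheets}

We arrive at the main result.

\begin{theorem}\label{thm:main}
There is $k_0>0$ such that for every periodic $k$-quasiline $\Gamma$ with $k\le k_0$ there is a continuous map $z\colon[0,\infty)\times\R\to\C$, with $z(t,x+1)=z(t,x)+1$, that has the following properties.
\begin{enumerate}[label=\normalfont(\roman*)]
\item\label{it:m1} $z(0,\cdot)$ is a homeomorphism of $\R$ onto $\Gamma$.
\item\label{it:m2} $z$ is a flat solution with $\delta\le C_0k$ on $[0,T]\times\R$, for every $T$.
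\item\label{it:m3} For $t>0$, $z$ is a $C^1$ solution of \eqref{eq:BR}, and $z(t,\cdot)$ is real analytic and bi-Lipschitz.
\item\label{it:m4} As $t\to\infty$, $z(t,x)-x$ converges to a constant in $C^1(\R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z^N$ be the solution from Proposition~\ref{prop:points}. Define $Z_N(t,x):=N^{-1}z^N(Nt,Nx)$ for $0\le t\le N$ and $x\in N^{-1}\Z$, and interpolate linearly in $x$. By \eqref{eq:power}, for lattice points with $|x-y|\le1$,
\begin{equation}\label{eq:holder}
|x-y|^{1+\eta}\lesssim|Z_N(t,x)-Z_N(t,y)|\lesssim|x-y|^{1-\eta}.
\end{equation}
For $|x-y|\ge1$ the middle term is comparable to $|x-y|$, by \eqref{eq:long}. For a $1$-periodic Lipschitz function $\varphi$, \eqref{eq:weak} becomes
\begin{equation}\label{eq:riemann}
\frac{\mathrm d}{\mathrm dt}\,\frac1N\sum_x\varphi(x)\overline{Z_N}(t,x)=\frac1{2iN^2}\sum_{x\ne y}(\varphi(x)-\varphi(y))\cot\pi(Z_N(t,x)-Z_N(t,y)),
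\end{equation}
with sums over the lattice points in $[0,1)$. The summands on the right are at most a constant times $\|\varphi'\|_\infty\dist(x-y,\Z)^{-\eta}$.

Taking for $\varphi$ a non-negative bump of width $\sigma\in[4/N,1]$ and discrete mean $1$, we find
\[
|Z_N(t,x)-Z_N(t',x)|\lesssim\sigma^{1-\eta}+\sigma^{-2}|t-t'|.
\]
With \eqref{eq:holder} and $Z_N(0,0)=0$, this shows that a subsequence converges locally uniformly to a continuous map $z$. The lower bounds pass to the limit, so $z(t,\cdot)$ is injective, and then so does the bound $\delta\le C_0k$. In \eqref{eq:riemann}, the terms with $\dist(x-y,\Z)<\sigma$ contribute $O(\|\varphi'\|_\infty\sigma^{1-\eta})$ uniformly in $N$, and the other terms form a convergent Riemann sum. After integrating in time we obtain \eqref{eq:weak} for $z$. This proves \ref{it:m2}.

Since $\Gamma$ is closed, $z(0,\R)\subseteq\Gamma$. The map $f^{-1}\circ z(0,\cdot)\colon\R\to\R$ is continuous and injective and commutes with the unit translation, so it is a homeomorphism. This proves \ref{it:m1}. Theorem~\ref{thm:reg} gives \ref{it:m3}. Finally, \eqref{eq:flatten} with $T=2t$ shows that $\partial_xz\to1$ uniformly, and $\int_0^1z\dd x$ is constant by \eqref{eq:weak} with $\varphi=1$. This proves \ref{it:m4}.
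\end{proof}

\subsection{Comparison with earlier results}\label{sec:compare}

The graph of a $1$-periodic Lipschitz function $u$ is a periodic $k$-quasiline with $k\le\frac12\|u'\|_\infty$, as one sees from $f(w)=w+iu(\re w)$. For periodic sheets, Theorem~\ref{thm:main} therefore extends the existence theorem of \cite{DR88} in three respects.
\begin{enumerate}[(i)]
\item For graphs, the slope only has to be small in $L^\infty$, rather than in the Wiener algebra.
\item The curve need not be a graph in any direction, even locally.
\item The curve need not be rectifiable.
\end{enumerate}
Theorem~\ref{thm:reg} dispenses with the rectifiability and with the upper and lower bounds on the strength that are assumed in \cite{Le02,Wu06}. It does not contain those results, which are local, whereas we require periodicity and flatness at all scales.

\section{Applications to the formation of singularities}\label{sec:sing}

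The class of periodic $k$-quasilines is invariant under complex conjugation. We apply Theorem~\ref{thm:main} to the conjugate of $\Gamma$ and replace $z$ by $\overline z(-t,x)$. This gives the first assertion of the next corollary.

\begin{cor}\label{cor:sing}
For every periodic $k_0$-quasiline $\Gamma$ there is a periodic solution of \eqref{eq:BR} on $(-\infty,0)$ that is real analytic in $x$, tends to a flat sheet in $C^1$ as $t\to-\infty$, and converges uniformly to a homeomorphic parametrization of $\Gamma$ as $t\uparrow0$. In particular, analytic sheets that are arbitrarily $C^1$-close to the flat sheet can, in finite time,
\begin{enumerate}[label=\normalfont(\roman*)]
\item form corners;
\item roll up into a logarithmic spiral with infinitely many turns;
\item converge to a curve of Hausdorff dimension larger than one, while their length per period tends to infinity.
\end{enumerate}
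\end{cor}

\begin{proof}
It remains to give the curves. For (i), take the graph of $k_0\dist(\cdot,\Z)$, as in Section~\ref{sec:compare}.

For (ii), let $f(w)=w\,|4w|^{ik_0}$ for $|w|\le\frac14$ and $f(w)=w$ in the rest of the strip $|\re w|\le\frac12$, and extend $f$ by $f(w+1)=f(w)+1$. Then $\|\mu\|_\infty\le k_0/2$, and near the origin $f(\R)$ is a logarithmic spiral with two arms.

For (iii), we use the Julia set of $w^2+c$ for small $c\ne0$. It moves holomorphically with $c$, so it is the image of the unit circle under a quasiconformal map $\phi_c$ of $\C$ whose Beltrami coefficient tends to $0$ uniformly as $c\to0$, see \cite[Chapter 12]{AIM09}. Its Hausdorff dimension is $1+|c|^2/(4\log2)+o(|c|^2)$ by \cite{Ru82}. Define $f$ by $e^{2\pi if(w)}=\phi_c(e^{2\pi iw})-\phi_c(0)$. For small $c$, $f(\R)$ is a periodic $k_0$-quasiline of the same dimension. The assertion on the length follows from its lower semicontinuity under uniform convergence.
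\end{proof}

\begin{remark}
By Theorem~\ref{thm:reg}, none of these three solutions can be continued beyond $t=0$ as a flat solution.
\end{remark}

\section{Tent space estimates on chord-arc curves}\label{sec:tent}

We finish with a third use of the domination, which describes the vorticity at the singular time. Suppose that $\Gamma$ is a \emph{chord-arc curve}: it has an arclength parametrization $\zeta\colon\R\to\Gamma$ with $|s-s'|\le K|\zeta(s)-\zeta(s')|$. This is the case in Corollary~\ref{cor:sing}(i) and (ii). Let $\omega$ be the image of Lebesgue measure under $\zeta^{-1}\circ z(0,\cdot)$, so that $2\omega$ is the vorticity in the arclength variable. In this section the constants may depend on $K$, which need not be close to $1$.

Let $\mathcal D$ be the set of dyadic intervals. We say that $(c_S)_{S\in\mathcal D}$ belongs to $T^{\infty,2}$ if $\sum_{S\subseteq S_0}c_S^2|S|\lesssim|S_0|$ for all $S_0\in\mathcal D$. By the theorem of Dorronsoro and Jones for Lipschitz functions of one variable \cite{Do85,Jo89}, this holds for
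\[
\Omega_S:=\inf_{U\text{ affine}}\ \frac1{|S|}\sup_{3S}|\zeta-U|.
\]

\begin{lemma}\label{lem:tent}
Let $\kappa(S,S'):=|S||S'|/(|S|+|S'|+\dist(S,S'))^2$. If $c\in T^{\infty,2}$ is non-negative, then $c^*_S:=\sup_{S'\in\mathcal D}\kappa(S,S')^{2/3}c_{S'}$ belongs to $T^{\infty,2}$.
\end{lemma}

\begin{proof}
Let $S\subseteq S_0$. If $S'\not\subseteq3S_0$, then $\kappa(S,S')\le|S|/|S_0|$. As $c$ is bounded,
\[
(c_S^*)^2\lesssim\Bigl(\frac{|S|}{|S_0|}\Bigr)^{4/3}+\sum_{S'\subseteq3S_0}\kappa(S,S')^{4/3}c_{S'}^2.
\]
We multiply by $|S|$, sum over $S\subseteq S_0$, and use that
\[
\sum_{S\in\mathcal D}\kappa(S,S')^{4/3}|S|\lesssim\sum_{j\in\Z}(2^j+|S'|)\Bigl(\frac{2^j|S'|}{(2^j+|S'|)^2}\Bigr)^{4/3}\lesssim|S'|.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:Ainfty}
If the curve $\Gamma$ in Theorem~\ref{thm:main} is chord-arc, then $\omega$ is absolutely continuous and its density is an $A_\infty$ weight.
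\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm:dom} on $[0,T]$ and let $T\to\infty$. By Lemma~\ref{lem:decay} the contribution from time $T$ disappears, so
\begin{equation}\label{eq:trace}
a(0,I)\lesssim\sup\Bigl\{\Bigl(\frac{|I||I'|}{|J|^2}\Bigr)^\gamma\beta(0,I'):I\cup I'\subseteq J\Bigr\}.
\end{equation}
Let $S(I)$ be the interval with $\zeta(S(I))=z(0,I)$, so that $\omega(S(I))=|I|$. By \eqref{eq:power} and the chord-arc condition,
\[
\Bigl(\frac{|I|}{|J|}\Bigr)^{1+\eta}\lesssim\frac{|S(I)|}{|S(J)|}\lesssim\Bigl(\frac{|I|}{|J|}\Bigr)^{1-\eta}\qquad\text{for }I\subseteq J.
\]
In particular $\omega$ is doubling. If $S'\in\mathcal D$ meets $S(I')$ and $|S(I')|\le|S'|<2|S(I')|$, then $S(I')\subseteq3S'$ and $\beta(0,I')\lesssim\Omega_{S'}$. As $\gamma/(1+\eta)\ge\frac23$, \eqref{eq:trace} yields $a(0,I)\lesssim\Omega^*_S$ whenever $S=S(I)$ is dyadic.

Let $S_\pm$ be the two halves of $S=S(I)=[p,q]$. The definition of $a$ gives
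\[
\Delta_S:=\frac{|\omega(S_+)-\omega(S_-)|}{\omega(S)}\le2a(0,I)+\frac{|2\zeta(\frac{p+q}2)-\zeta(p)-\zeta(q)|}{|\zeta(q)-\zeta(p)|}\lesssim\Omega^*_S.
\]
By Lemma~\ref{lem:tent}, $\Delta\in T^{\infty,2}$.

We conclude with the argument of Fefferman, Kenig and Pipher \cite{FKP91}. Let $w_j$ be equal to $\omega(S)/|S|$ on each $S\in\mathcal D$ of length $2^{-j}$. Doubling gives $\sup\Delta_S<1$. Hence, for $S_0\in\mathcal D$ with $|S_0|\ge2^{-j}$,
\[
\log\frac{\omega(S_0)}{|S_0|}-\frac1{|S_0|}\int_{S_0}\log w_j=-\frac1{2|S_0|}\sum_{S\subseteq S_0,\ |S|>2^{-j}}|S|\log(1-\Delta_S^2)\lesssim1.
\]
So the $w_j$ are dyadic $A_\infty$ weights uniformly in $j$, and they satisfy a uniform reverse H\"older inequality on dyadic intervals. Their weak limit $\omega$ therefore has a density satisfying the same inequality. By doubling, the inequality holds on all intervals, which means that the density is in $A_\infty$.
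\end{proof}

\end{document}
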